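# Lacunary Divisibility, Specification and Wiener's Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an integer Laurent polynomial without cyclotomic factors divides a sum of polynomials with logarithmically separated supports only if it divides every summand, and that a constant separation fails for every toral polynomial. This answers a question of Lind and Schmidt. It follows that every algebraic $\mathbb Z^d$-action of completely positive entropy has non-uniform specification and is universal. The proofs combine a local form of Wiener's Theorem with the geometry of numbers.

## 1. Introduction

Let $R=\mathbb Z[u_1^{\pm1},\dots,u_d^{\pm1}]$. We identify a Laurent series $a=\sum_k a_ku^k$ with the array of its coefficients, and $\|a\|_1,\|a\|_2,\|a\|_\infty$ are the norms of this array. Distances and diameters in $\mathbb Z^d$ refer to $|k|=\max|k_i|$, and $B_n=\{k:|k|\le n\}$. Let $\mathbb S^d$ be the unit torus in $\mathbb C^d$ with its normalized measure. For $f\in R\setminus\{0\}$ put
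$$U(f)=\{\zeta\in\mathbb S^d: f(\zeta)=0\},\qquad M(f)=\exp\int_{\mathbb S^d}\log|f|.$$
The Mahler measure $M$ is multiplicative, and $M(f)\ge1$.

We call $f$ *primitive* if its coefficients have no common divisor, and *admissible* if $M(\varphi)>1$ for each irreducible factor $\varphi$ of $f$. By [Bo], admissibility means that $f$ has no factor $\Phi(u^b)$ with $\Phi$ cyclotomic and $b\ne0$.

An irreducible $f$ is *toral* if it divides every element of $R$ that vanishes on $U(f)$, and *atoral* otherwise. By [LSV], $f$ is toral exactly when $U(f)$ is nonempty of dimension $d-1$. Salem polynomials and $3+u_1+u_1^{-1}+u_2+u_2^{-1}$ are toral and admissible.

Our starting point is the following result.

**Theorem 1** (D. Lind, K. Schmidt [LS2]). *Let $f\in R$ be irreducible and atoral. For every $H$ there is $L$ with the following property. If $p,q\in R$, $\|p\|_\infty,\|q\|_\infty\le H$, $\operatorname{dist}(\operatorname{supp}p,\operatorname{supp}q)\ge L$, and $f\mid p+q$, then $f\mid p$ and $f\mid q$.*

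A consequence is *lacunary independence*: $f$ divides a sum of sufficiently separated translates of polynomials from a fixed finite set only if it divides each of them. The proof uses summable homoclinic points, which do not exist for toral $f$. Lind and Schmidt ask whether their results hold without atorality. We answer both parts of this question.

**Theorem 2.** *For every admissible $f$ there is $C$ with the following property. Let $H\ge2$ be an integer, and let nonzero $p_1,\dots,p_s\in R$ satisfy $\|p_j\|_\infty\le H$ and*
$$\operatorname{dist}(\operatorname{supp}p_i,\operatorname{supp}p_j)\ge C\log(H+\operatorname{diam}\operatorname{supp}p_j),\qquad i\ne j.$$
*If $f\mid p_1+\dots+p_s$, then $f\mid p_j$ for all $j$.*

In particular, every admissible $f$ has lacunary independence. No other $f$ has it: if $\Phi(u^b)\mid f$, then $f$ divides $(u^{Nb}-1)f/\Phi(u^b)$ for arbitrarily large $N$.

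Logarithmic gaps go back to H. Lenstra [Le], and to [AKS] in two variables. There the gap lies in one exponent and grows with the size of the whole sum. In Theorem 2 it does not depend on $s$, and the supports may surround one another.

**Theorem 3.** *Let $f$ be irreducible and toral. For every $L$ there is $q\in R$ such that*
$$\|q\|_\infty\le\tfrac12\|f\|_1,\qquad \operatorname{supp}q\cap B_L=\emptyset,\qquad f\mid 1+q.$$

Thus the conclusion of Theorem 1 characterizes the atoral polynomials. We do not determine the least possible growth of the gap for toral $f$.

Theorem 2 has a dynamical counterpart. An *algebraic action* is an action $\alpha$ of $\mathbb Z^d$ by automorphisms of a compact abelian group $X$ with a metric $\varrho$. Its entropy is taken with respect to Haar measure and equals the topological entropy. The basic examples are the shifts on the groups
$$X_f=\Big\{x\in(\mathbb R/\mathbb Z)^{\mathbb Z^d}:\ \sum_jf_jx_{k+j}=0\ \text{ for all }k\Big\},\qquad f\in R.$$

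We say that $\alpha$ has *logarithmic specification* if for every $\varepsilon>0$ there is $C$ with the following property. For any finite nonempty sets $S_1,\dots,S_s\subset\mathbb Z^d$ such that
$$\operatorname{dist}(S_i,S_j)\ge C\log(2+\operatorname{diam}S_j),\qquad i\ne j,\tag{1}$$
and any $x^1,\dots,x^s\in X$, there is $x\in X$ with $\varrho(\alpha^kx,\alpha^kx^j)<\varepsilon$ for all $j$ and $k\in S_j$. The weaker requirement of such shadowing for cubes of side $n$ with disjoint collars of width $o(n)$ is called *non-uniform specification* [CM].

For $d=1$ non-uniform specification was proved for ergodic automorphisms by B. Marcus [Ma] and M. Dateyama [Da]. Constant gaps are impossible in general [Li]. For $d>1$ specification is known for expansive actions of completely positive entropy [LS1] and for $X_f$ with atoral $f$ [LSV]. To our knowledge the toral case has remained open. We treat all algebraic actions.

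**Theorem 4.** *An algebraic $\mathbb Z^d$-action has logarithmic specification if and only if it has completely positive entropy.*

**Corollary.** *Let $\alpha$ be an algebraic $\mathbb Z^d$-action of completely positive entropy $h(\alpha)$. Every free ergodic measure-preserving $\mathbb Z^d$-action on a standard probability space with entropy less than $h(\alpha)$ is isomorphic to $(X,\alpha,\nu)$ for some invariant measure $\nu$.*

For automorphisms of tori this is a theorem of A. Quas and T. Soo [QS].

An action is *Bohr chaotic* if for every bounded array $\omega$ with $\limsup_N N^{-d}\sum_{k\in[0,N)^d}|\omega_k|>0$ there are $\psi\in C(X)$ and $x\in X$ such that
$$\limsup_{N\to\infty}N^{-d}\Big|\sum_{k\in[0,N)^d}\omega_k\psi(\alpha^kx)\Big|>0.$$
A. Fan, K. Schmidt and E. Verbitskiy [FSV] showed that this property requires positive entropy. They proved the converse for $X_f$ when $d=1$ or when there are summable homoclinic points, and left the remaining case open.

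**Theorem 5.** *Every algebraic $\mathbb Z^d$-action of positive entropy is Bohr chaotic.*

Denote by $W$ the algebra of Laurent series with $\|a\|_1<\infty$, viewed as functions on $\mathbb S^d$. If $U(f)=\emptyset$, then $1/f\in W$ by Wiener's Theorem. If $f$ is atoral, then $Q/f\in W$ for some $Q\in R$ coprime to $f$ [LSV]. For toral $f$ there is no such $Q$.

We therefore invert a function only where it is large, as S. Favorov does for Fourier quasicrystals [F1], and then exploit the integrality of the resulting object. The tool is the following theorem.

**Theorem 6** (local Wiener Theorem; [F1], [F2]). *For $f\in W$ and $\varepsilon>0$ there is $h\in W$ such that $fh=1$ at all points where $|f|\ge\varepsilon$.*

Favorov proves this for series with arbitrary real frequencies; we need only the periodic case, which is classical. It yields a substitute for exact division.

**Theorem 7.** *Let $f$ be primitive and admissible. There are $Q\in R$ coprime to $f$ and complex Laurent polynomials $h,e$ such that $Q=fh+e$ and $\|e\|_1\le1/2$.*

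## 2. Wiener's Theorem and integer polynomials

We first find an integer polynomial that is small on the zero set. The lemma is an analog of Fekete's theorem on sets of capacity less than one. Auxiliary polynomials were also used for toral $f$ by V. Dimitrov [Di], in the study of periodic points.

**Lemma 1.** *Let $\varphi\in R$ be primitive and irreducible with $M(\varphi)>1$. There is $P\in R$, not divisible by $\varphi$, such that $|P|\le1/2$ on $U(\varphi)$.*

**Proof.** After multiplication by a monomial, the least and greatest degrees of $\varphi$ in $u_i$ are $0$ and $a_i$. Not all $a_i$ vanish. Take the boxes $F=[0,\ell]^d$ and $B=\prod[0,\ell+a_i]$ in $\mathbb Z^d$, and put $D=\#B-\#F$. Then $1\le D=O(\ell^{d-1})$.

The lattice $\Lambda=\varphi\,\mathbb Z^F$ consists of all multiples of $\varphi$ supported in $B$. Let $V\subset\mathbb R^B$ be its span. By Gauss's lemma $\Lambda=V\cap\mathbb Z^B$. Hence the orthogonal projection $\pi$ onto $V^\perp$ maps $\mathbb Z^B$ onto a lattice of rank $D$ and covolume $1/\operatorname{covol}\Lambda$.

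The number $(\operatorname{covol}\Lambda)^2$ is the determinant of the form $\psi\mapsto\int|\varphi\psi|^2$ on $\mathbb C^F$. Let $\psi_j$ be an orthonormal basis of its eigenvectors. Then $\sum_j|\psi_j|^2\equiv\#F$ on $\mathbb S^d$, and Jensen's inequality gives
$$\log(\operatorname{covol}\Lambda)^2=\sum_j\log\int|\varphi|^2|\psi_j|^2\ge\sum_j\int|\psi_j|^2\log|\varphi|^2=2\,\#F\log M(\varphi).$$
By Minkowski's theorem there is $P\in\mathbb Z^B\setminus\Lambda$ with
$$\|\pi P\|_2\le\sqrt D\,M(\varphi)^{-\#F/D}\le\sqrt D\,\exp(-c\ell),$$
where $c>0$ does not depend on $\ell$. Elements of $V$ vanish on $U(\varphi)$. On this set, therefore, $|P|=|\pi P|\le\sqrt{\#B}\,\|\pi P\|_2$, which is at most $1/2$ for large $\ell$. ∎

**Proof of Theorem 7.** If $f$ is a unit, take $Q=1$ and $e=0$. Otherwise let $\varphi_1,\dots,\varphi_s$ be its distinct irreducible factors, and let $P_i$ be given by Lemma 1. Put
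$$P=\sum_iP_i^{\,l}\prod_{j\ne i}\varphi_j.$$
Only the $i$-th term survives modulo $\varphi_i$ and on $U(\varphi_i)$. So $P$ is coprime to $f$, and $|P|<1/2$ on $U(f)$ for large $l$. By compactness there is $\varepsilon>0$ such that $|P|\le1/2$ wherever $|f|\le\varepsilon$.

Theorem 6 gives $h_0\in W$ such that $1-fh_0$ vanishes wherever $|f|\ge\varepsilon$. Hence $e_0=P^i(1-fh_0)$ satisfies $\sup|e_0|<1$ for large $i$. By Wiener's Theorem this supremum is the spectral radius of $e_0$ in $W$. Thus $\|e_0^{\,j}\|_1\le1/4$ for some $j$.

Put $Q=P^{ij}$. Then $e_0^{\,j}=Q-fh_1$ with $h_1\in W$. Choose a partial sum $h$ of $h_1$ with $\|f\|_1\|h-h_1\|_1\le1/4$, and put $e=Q-fh$. ∎

## 3. Logarithmic gaps and toral polynomials

Theorem 7 will be applied to the quotient $(p+q)/f$, so we need a bound for its coefficients. We use the smooth division of [LSV], but on a slightly displaced torus. There the complex conjugate of $f$ is coprime to $f$ even when $f$ is toral.

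Let $f$ be primitive and not a unit. Each of its irreducible factors has at least two terms. Fix $v\in\mathbb Z^d$ such that $k\mapsto\langle v,k\rangle$ is nonconstant on the support of each of them.

**Lemma 2.** *For every $a\in\mathbb N$ there are $A,t,n_0$ such that for each integer $n\ge n_0$ there is $g\in R$, coprime to $f$ and supported in $B_t$, with the following property. If $r\in R$, the product $y=fr$ is supported in $\{k:\langle v,k\rangle\ge-n\|v\|_1\}$, and $|y_k|\le(n+|k|)^a$ for all $k$, then*
$$|(gr)_k|\le n^A\quad\text{for } |k|\le2n.$$

**Proof.** Put $\rho=1+1/n$. For $\varphi\in R$ let
$$\varphi_\rho=\sum_j\varphi_j\rho^{-2\langle v,j\rangle}u^{-j}.$$
The map $\varphi\mapsto\varphi_\rho$ extends to an automorphism of $\mathbb Q[u_1^{\pm1},\dots,u_d^{\pm1}]$. By the choice of $v$, for each irreducible factor $\varphi$ of $f$ the polynomials $\varphi_\rho$ with different $\rho$ are not associates. Hence $f_\rho$ and $f$ are coprime over $\mathbb Q$ for all large $n$.

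Let $N=a+d+3$ and $b=\max\{|\langle v,j\rangle|:j\in\operatorname{supp}f\}$, and put
$$c_n=(n(n+1))^{2bN},\qquad g=c_nf_\rho^{\,N}.$$
Then $g\in R$, and its support lies in a cube independent of $n$. Since $f$ is primitive, $g$ is coprime to $f$ in $R$ for large $n$.

On $\mathbb S^d$ consider $F(\zeta)=\sum_jf_j\rho^{-\langle v,j\rangle}\zeta^j$ and $G=\overline F^{\,N}/F$, with $G=0$ where $F=0$. The function $z\mapsto\bar z^N/z$ is of class $C^{N-2}$ on $\mathbb C$. So $G$ is bounded in $C^{N-2}$ uniformly in $n$, and its Fourier coefficients satisfy
$$|G_j|\le C_1(1+|j|)^{-a-d-1}.$$
Put $E_j=\rho^{\langle v,j\rangle}G_j$. Comparing coefficients in $FG=\overline F^{\,N}$, we get $fE=f_\rho^{\,N}$. Since $f$ and $r$ have finite supports, $gr=c_nEy$.

For $|k|\le2n$ and $l\in\operatorname{supp}y$ we have $\langle v,k-l\rangle\le3n\|v\|_1$ and $n+|l|\le3n(1+|k-l|)$. Therefore
$$|(gr)_k|\le c_nC_1\exp(3\|v\|_1)\,(3n)^a\sum_j(1+|j|)^{-d-1}\le n^A$$
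for a suitable $A$ and all $n\ge2$. ∎

**Lemma 3.** *Let $f$ be admissible. There is $v\in\mathbb Z^d\setminus\{0\}$ such that for every $a\in\mathbb N$ there is $C>0$ with the following property. Let $n\ge2$ be an integer, and let $p,q\in R$ satisfy*
$$\operatorname{supp}p\subset B_n,\qquad\operatorname{supp}q\subset\{k:\langle v,k\rangle\ge0\},\qquad|p_k|+|q_k|\le(n+|k|)^a,$$
$$\operatorname{dist}(\operatorname{supp}p,\operatorname{supp}q)\ge C\log n.$$
*If $f\mid p+q$, then $f\mid p$.*

**Proof.** The supports are disjoint, so the greatest common divisor of the coefficients of $f$ divides $p$. We may thus assume that $f$ is primitive and not a unit, and that $p\neq0$. Take $v$ as above. We may also assume that $n$ exceeds any given constant, since replacing $n$ by $\max(n,n_0)$ only changes $C$.

Write $p+q=fr$. Take $g,A$ from Lemma 2 and $Q,h,e$ from Theorem 7. Choose $t$, independent of $n$, so that $f,g,Q,h,e$ are supported in $B_t$. Put
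$$m=\lceil A\log_2n\rceil+1,\qquad\lambda=(m+1)t,\qquad z=Q^mgr\in R.$$
We have $Q^m=fh_m+e^m$, where $h_m=h\sum_{i<m}Q^ie^{m-1-i}$ is supported in $B_{mt}$. Hence
$$z=h_mg\,(p+q)+e^m\,gr.\tag{2}$$

Let $\Delta(k)=\operatorname{dist}(k,\operatorname{supp}p)$. Choose $C$ so that $C\log n>2\lambda+2t$, and assume $n\ge\lambda+2t+mt$. Consider a point $k$ with
$$\lambda<\Delta(k)\le\lambda+2t.$$
Its distance from $\operatorname{supp}(p+q)$ exceeds $\lambda$, so the first term in (2) vanishes at $k$. Also $k+B_{mt}\subset B_{2n}$, so the second term is at most $2^{-m}n^A<1$ in modulus. Since $z_k$ is an integer, $z_k=0$.

Let $z'$ be the restriction of $z$ to $\{\Delta\le\lambda\}$. Then $z-z'$ is supported in $\{\Delta>\lambda+2t\}$, and
$$fz'+f(z-z')=Q^mgp+Q^mgq.$$
The first terms on both sides are supported in $\{\Delta\le\lambda+t\}$, and the second terms outside this set. Hence $fz'=Q^mgp$. As $Q$ and $g$ are coprime to $f$, we get $f\mid p$. ∎

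**Proof of Theorem 2.** Choose a point of $\bigcup_j\operatorname{supp}p_j$ at which $\langle v,k\rangle$ is least. After a translation this point is $0$; say it belongs to $\operatorname{supp}p_j$. Apply Lemma 3 with
$$a=1,\qquad p=p_j,\qquad q=\sum_{i\ne j}p_i,\qquad n=H+\operatorname{diam}\operatorname{supp}p_j.$$
We get $f\mid p_j$. Remove $p_j$ and repeat. ∎

**Proof of Theorem 3.** A toral polynomial is primitive. Normalize $f$ as in Lemma 1, and write $b^*(u)=b(u^{-1})$. Put $F=B_L$ and $F'=\prod[-L-a_i,L]$. The restriction $(fr)|_F$ depends only on $r|_{F'}$, which defines a linear map $T:\mathbb R^{F'}\to\mathbb R^F$.

The transpose of $T$ is multiplication by $f^*$, which is injective modulo every prime. Hence $T\mathbb Z^{F'}=\mathbb Z^F$. Choose $r^0\in\mathbb Z^{F'}$ with $Tr^0=1$, where $1$ denotes the constant polynomial.

Let $V=\ker T$ and $\Lambda=V\cap\mathbb Z^{F'}$. For $\zeta\in U(f)$ the array $(\zeta^{-k})$ is annihilated by $f$. Let $V_0\subset V$ be spanned by the restrictions to $F'$ of the real and imaginary parts of these arrays.

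We claim that $V_0+\Lambda$ is dense in $V$. Otherwise some nonzero linear functional on $V$ vanishes on $V_0$ and is integral on $\Lambda$. Since $\Lambda$ is a direct summand of $\mathbb Z^{F'}$, this functional is given by some $b\in\mathbb Z^{F'}$. Then $b^*$ vanishes on $U(f)$, so $b=f^*c$ with $c\in R$. Comparing degrees gives $\operatorname{supp}c\subset F$. Thus $b$ lies in the range of the transpose of $T$ and vanishes on $V$, a contradiction.

Next, the real polynomial multiples of $f$ are dense in the real space $c_0(\mathbb Z^d)$. Indeed, if $b\in\ell^1$ annihilates them, then $f^*b=0$ on $\mathbb S^d$, and so $b=0$.

Choose a real Laurent polynomial $w^0$ with $\|fw^0-1\|_\infty<1/4$, and with this norm so small that $w^0|_{F'}$ is within $1/4$ of $r^0+V$ in the maximum norm. By the claim there are $r^1\in r^0+\Lambda$ and a bounded real array $z$ on $\mathbb Z^d$ such that
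$$fz=0,\qquad|w^0_k+z_k-r^1_k|<1/2\quad(k\in F').$$
Let $\theta$ be a compactly supported Lipschitz function on $\mathbb R^d$ equal to $1$ near $0$. Put $w_k=w^0_k+\theta(k/\tau)z_k$. For large $\tau$ we have $w=w^0+z$ on $F'$ and $\|fw-1\|_\infty<1/2$.

Let $r_k$ be an integer nearest to $w_k$. Then $r\in R$ and $r|_{F'}=r^1$, so $q=fr-1$ vanishes on $B_L$. Moreover, $\|q\|_\infty<\frac12+\frac12\|f\|_1$. Since $\|q\|_\infty$ and $\|f\|_1$ are integers, $\|q\|_\infty\le\frac12\|f\|_1$. ∎

## 4. Specification for algebraic actions

For $t\in\mathbb R/\mathbb Z$ let $\|t\|$ be the distance to $0$, and write $[b,x]=\sum b_kx_k$. A polynomial $b\in R$ annihilates $X_f$ under this pairing exactly when $f\mid b$.

The dual group $\mathfrak M$ of any algebraic action is a countable $R$-module. Its submodules correspond to algebraic factors, and $R/fR$ corresponds to $X_f$. We use the following facts from [LSW]; see also [S].

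* For a prime ideal $\mathfrak p$, the action dual to $R/\mathfrak p$ has positive entropy exactly when $\mathfrak p=0$ or $\mathfrak p=\varphi R$ with $M(\varphi)>1$. Call such primes *positive*.
* An algebraic action has positive entropy exactly when some associated prime of $\mathfrak M$ is positive. It has completely positive entropy exactly when all of them are positive.

To pass from divisibility to approximation we need a quantitative form of Kronecker's theorem. The proof follows Bohr and Jessen [BJ], with a positivity argument of the kind used by Banaszczyk [Ba].

**Lemma 4.** *Let $I$ be finite, let $Y$ be a closed subgroup of $(\mathbb R/\mathbb Z)^I$, and let $\xi\in(\mathbb R/\mathbb Z)^I$. Let $\eta_k>0$ and $N_k\in\mathbb N$ satisfy $\sum_k\eta_k^{-2}N_k^{-1}\le1$. Suppose that every $b\in\mathbb Z^I$ with $|b_k|\le N_k+1$ that annihilates $Y$ also annihilates $\xi$. Then there is $w\in Y$ with $\|w_k-\xi_k\|\le\eta_k$ for all $k$.*

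**Proof.** Put
$$\Psi(w)=\prod_k\big(1+\cos2\pi(w_k-\xi_k)\big)^{N_k}=\sum_bc(b)\exp(2\pi i[b,w-\xi]),$$
where $c(b)=\prod_k2^{-N_k}\binom{2N_k}{N_k+b_k}\ge0$. For $|j|\le N$ we have
$$\frac{N-j}{N+j+1}+\frac{N+j}{N-j+1}\ge\frac{2N}{N+1}.$$
It follows that, for every $b$, the $b$-th coefficient of $\Psi(w)\cos2\pi(w_k-\xi_k)$ is at least $c(b)N_k/(N_k+1)$.

Integrate over $Y$ with respect to Haar measure. Only the frequencies $b$ that annihilate $Y$ contribute, and for them $[b,\xi]=0$ by hypothesis. Hence $\int\Psi\ge c(0)>0$ and
$$\int\Psi(w)\big(1-\cos2\pi(w_k-\xi_k)\big)\,dw\le\frac1{N_k+1}\int\Psi(w)\,dw.$$
So some $w\in Y$ satisfies $\sum_k\eta_k^{-2}(1-\cos2\pi(w_k-\xi_k))\le1$. It remains to use $1-\cos2\pi t\ge8\|t\|^2$. ∎

**Lemma 5.** *Let $f$ be admissible or zero, and let $\varepsilon>0$. There is $C$ such that for any sets $S_j$ satisfying (1) and any $x^j\in X_f$ there is $x\in X_f$ with $\|x_k-x^j_k\|\le\varepsilon$ for all $j$ and $k\in S_j$.*

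**Proof.** The case $f=0$ is trivial. Otherwise take $v$ from Lemma 3, and let $k_j\in S_j$ minimize $\langle v,k\rangle$ on $S_j$. Number the sets so that $\langle v,k_1\rangle\ge\langle v,k_2\rangle\ge\cdots$. Put $\sigma=\sum_k(1+|k|)^{-d-1}$ and $\eta=\varepsilon/\sigma$.

We construct points $w^1,w^2,\dots\in X_f$ in turn. At step $j$ let $I=S_1\cup\dots\cup S_j$. Define $\xi$ to be $x^j-w^1-\dots-w^{j-1}$ on $S_j$ and $0$ on the rest of $I$. We claim that there is $w^j\in X_f$ with
$$\|w^j_k-\xi_k\|\le\eta_k:=\eta\,(1+|k-k_j|)^{-d-1},\qquad k\in I.\tag{3}$$

After a translation, $k_j=0$ and $I\subset\{k:\langle v,k\rangle\ge0\}$. Set
$$N_k=\lceil\sigma\eta^{-2}(1+|k|)^{3d+3}\rceil,\qquad n=\operatorname{diam}S_j+\lceil\sigma\eta^{-2}\rceil+2.$$
Then $\sum\eta_k^{-2}N_k^{-1}\le1$ and $N_k+1\le(n+|k|)^{3d+4}$.

Let $b\in\mathbb Z^I$ annihilate $X_f$ and satisfy $|b_k|\le N_k+1$. Write $b=p+q$, where $p$ is the restriction of $b$ to $S_j$. If $C$ in (1) is large enough in terms of $f$ and $\varepsilon$, then Lemma 3 with $a=3d+4$ gives $f\mid p$. Therefore
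$$[b,\xi]=[p,\,x^j-w^1-\dots-w^{j-1}]=0.$$
Lemma 4, applied to the projection of $X_f$ to the coordinates in $I$, now gives (3).

Put $x=\sum_jw^j$. The points $k_j$ are distinct, so for $k\in S_i$ we get
$$\|x_k-x^i_k\|\le\sum_{j\ge i}\eta\,(1+|k-k_j|)^{-d-1}\le\eta\sigma=\varepsilon.\qquad∎$$

**Lemma 6.** *A finitely generated $R$-module $\mathfrak N$ whose associated primes are all positive embeds in a finite direct sum of modules $R/f_iR$, where each $f_i$ is admissible or zero.*

**Proof.** The module $\mathfrak N$ embeds in the direct sum of its localizations $\mathfrak N_{\mathfrak p}$ at its finitely many associated primes. Each ring $R_{\mathfrak p}$ is a field or a discrete valuation ring with uniformizer $\varphi$, where $M(\varphi)>1$. So $\mathfrak N_{\mathfrak p}$ is a finite sum of modules $R_{\mathfrak p}$ and $R_{\mathfrak p}/\varphi^lR_{\mathfrak p}$. These contain $R$ and $R/\varphi^lR$, respectively.

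Multiply by a common denominator of the images of the generators of $\mathfrak N$. This is an automorphism of $\mathfrak N_{\mathfrak p}$, and it moves the image of $\mathfrak N$ into the sum of these submodules. ∎

**Proof of Theorem 4.** Suppose that $\alpha$ has completely positive entropy, and fix $\varepsilon>0$. Choose $\eta>0$ and finitely many characters $\chi_l:X\to\mathbb R/\mathbb Z$ such that the inequalities $\|\chi_l(x-x')\|\le\eta$ imply $\varrho(x,x')<\varepsilon$. They generate a submodule $\mathfrak N\subset\mathfrak M$, whose associated primes are positive. Let $Y$ be its dual group. By Lemma 6 we have equivariant surjective homomorphisms
$$\pi:X\to Y,\qquad\pi':\prod_iX_{f_i}\to Y.$$
Each $\chi_l$ is a character of $Y$. There is $b$ such that every $\chi_l\circ\pi'$ is an integer combination of coordinates with indices in $B_b$.

Given $S_j$ and $x^j$, choose $z^j$ with $\pi'z^j=\pi x^j$. Apply Lemma 5 in each factor to the sets $S_j+B_b$ and the points $z^j$, with an accuracy that is small in terms of $\eta$ and the $\chi_l$. This is allowed if $C$ in (1) is large enough. We obtain a point $z$ of the product. Any $x$ with $\pi x=\pi'z$ satisfies $\|\chi_l(\alpha^kx-\alpha^kx^j)\|\le\eta$ for $k\in S_j$, as required.

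Conversely, logarithmic specification passes to factors. On a factor with at least two points, apply it to one-point sets in $\ell\mathbb Z^d$, with $\ell$ large and fixed. This gives $2^{N^d}$ uniformly separated orbit pieces over a cube of side $\ell N$, so the factor has positive entropy. In particular, every associated prime of $\mathfrak M$ is positive. ∎

**Proof of the Corollary.** N. Chandgotia and T. Meyerovitch [CM] proved that a continuous $\mathbb Z^d$-action on a compact metric space with non-uniform specification realizes, by an invariant measure, every free ergodic action whose entropy is less than its topological entropy. Theorem 4 supplies this hypothesis, with collars of width $O(\log n)$. ∎

**Proof of Theorem 5.** We use Riesz products, as in [FSV]. The action has a factor $X_f$, where $f=0$ or $f$ is irreducible with $M(f)>1$. It suffices to treat this factor. Note that the conclusion of Theorem 2 is trivially true for $f=0$. Our function $\psi$ will be real, so we may replace $\omega$ by its real or imaginary part and assume that $\omega$ is real.

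Put $\psi_k(x)=\cos2\pi x_k$ and $\psi=\psi_0$. The polynomial $f$ divides neither $1$ nor $u^j\pm u^k$ for $j\ne k$, since these have Mahler measure $1$. Hence, with respect to Haar measure,
$$\int\psi_k=0,\qquad\int\psi_j\psi_k=0\quad(j\ne k),\qquad\int\psi_k^2=c\ge\tfrac12.$$

Take $\ell$ with $\ell/2\ge C\log(2+\ell/2)$, where $C$ comes from Theorem 2. Choose a coset $K$ of $\ell\mathbb Z^d$ such that
$$\limsup_{N\to\infty}N^{-d}\sum_{k\in K\cap[0,N)^d}|\omega_k|>0.$$
For finite $K'\subset K$ put
$$\Psi=\prod_{k\in K'}(1+\psi_k\operatorname{sgn}\omega_k)\ge0.$$

Given $j\in\mathbb Z^d$, form one block from $j$ and a nearest point of $K$, and regard the other points of $K'$ as one-point blocks. The blocks have diameter at most $\ell/2$ and mutual distances at least $\ell/2$. By Theorem 2 with $H=2$, a character occurring in $\Psi$ or $\psi_j\Psi$ is trivial on $X_f$ exactly when its part in each block is trivial. So the integrals factor over the blocks, and
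$$\int\Psi=1,\qquad\int\psi_j\Psi=\begin{cases}c\operatorname{sgn}\omega_j,&j\in K',\\0,&j\notin K'.\end{cases}$$

Let $\nu$ be a weak-star limit point of the probability measures $\Psi\,dx$ as $K'$ exhausts $K$. Then
$$\int N^{-d}\sum_{k\in[0,N)^d}\omega_k\psi(\alpha^kx)\,d\nu(x)=c\,N^{-d}\sum_{k\in K\cap[0,N)^d}|\omega_k|.$$
The integrands are uniformly bounded. By Fatou's lemma their upper limit is positive at some point $x$. ∎
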